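\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{defn}[thm]{Definition}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb R}
\newcommand{\bR}{\mathbf R}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\fC}{\mathfrak C}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fK}{\mathfrak K}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fV}{\mathfrak V}

\begin{document}

\title[Small cap decoupling for curves]{Sharp small cap decoupling for \\ nondegenerate curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study decoupling for nondegenerate curves in $\R^d$ below the canonical scale. Using a weighted form of the cone decoupling behind the regularity theory of restricted X-ray transforms, we determine the small cap $\ell^p$ decoupling constant, up to a factor $N^\epsilon$, for all $d\ge2$ and $p\ge2$. This proves the conjecture of Demeter, Guth and Wang on Vinogradov's mean value over short intervals in every dimension. As applications, we improve Heath-Brown's $k$-th derivative test for every $k\ge4$ and show that $|\zeta(\sigma+it)|\lesssim t^{0.46(1-\sigma)^{3/2}+\epsilon}$ for $1/2\le\sigma\le1$.
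\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge2$ and let $\gamma:[0,1]\to\R^d$ be a $C^{d+1}$ curve such that
\begin{equation}\label{nondeg}
\det\big(\gamma_i^{(j)}(t)\big)_{1\le i,j\le m}\ne0,\qquad t\in[0,1],\quad m=1,\dots,d.
\end{equation}
The case $m=d$ is the usual nondegeneracy condition. Every nondegenerate curve satisfies the other conditions on short arcs, after a permutation of the coordinates. For a dyadic number $N$, let $\cJ(N)$ be the set of dyadic subintervals of $[0,1]$ of length $1/N$, and let $t_J$ be the left endpoint of $J$. Given $\bR=(R_1,\dots,R_d)$ with
\begin{equation}\label{adm}
R_1\ge R_2\ge\dots\ge R_d>0,\qquad R_1\ge N,
\end{equation}
we put $\Pi=\prod_j[-R_j^{-1},R_j^{-1}]$ and
\[
\Theta(t;\lambda,\delta)=\Big\{\sum_{j=1}^d\lambda_j\gamma^{(j)}(t):|\lambda_j|\le\lambda\delta^{j-1}\Big\}+\Pi,\qquad \Theta_J=\Theta(t_J;|J|,|J|).
\]
We are interested in the $L^p$ norm of a sum of functions $f_J$ satisfying
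\begin{equation}\label{supp}
\supp\widehat{f_J}\subset\gamma(t_J)+B\Theta_J,\qquad J\in\cJ(N),
\end{equation}
with a fixed $B\ge1$. For large $B$ these sets contain $\gamma(J)+\Pi$.

If $R_d\ge N^d$, the caps in \eqref{supp} are the canonical ones. The sharp decoupling inequality is then due to Bourgain and Demeter \cite{BD} for $d=2$, and to Bourgain, Demeter and Guth \cite{BDG} in general. It contains the main conjecture in Vinogradov's mean value theorem (see also \cite{W}). Its counterpart for cones \cite{BGHS} is the main tool in the $L^p$ Sobolev theory of averages over curves \cite{PS,BGHS,KLO2}. Ko, Lee and Oh \cite{KLO} extended the latter to the conical sets generated by an arbitrary nondegenerate curve, and deduced sharp regularity estimates for restricted X-ray transforms in all dimensions.

These theorems rely on the fact that a piece of the problem, once rescaled, is a copy of the whole. This fails for \emph{small caps}, that is, when the arcs are shorter than the thickness $\Pi$ naturally allows. Small caps arise whenever an exponential sum is averaged over less than a full period. Their systematic study was begun by Demeter, Guth and Wang, who proposed the following extension of Vinogradov's mean value theorem \cite[Conjecture 2.6]{DGW}.

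\begin{conj}\label{conj}
Let $d\ge2$, $0\le\beta\le d-1$ and $p\ge2$. Then, for every $\epsilon>0$,
\begin{equation}\label{dgw}
\int_{[0,1]^{d-1}\times[0,N^{-\beta}]}\Big|\sum_{n=1}^Ne(nx_1+\dots+n^dx_d)\Big|^pdx\lesssim N^\epsilon\big(N^{\frac p2-\beta}+N^{p-\frac{d(d+1)}2}\big).
\end{equation}
\end{conj}

The cases $d=2$, and $d=3$ with $\beta\le3/2$, were proved in \cite{DGW}. Guth and Maldague \cite{GM} completed the case $d=3$ using small cap decoupling for the cone in $\R^3$. Further small cap estimates for the moment curve in $\R^3$ are due to Maldague and Oh \cite{MO}. In $\R^4$, an $L^{12}$ estimate of this kind is the basis of Bourgain's bound for $\zeta(\frac12+it)$ \cite{B}, and Demeter \cite{D} studied a one-parameter family of such estimates. We are not aware of a proof of Conjecture \ref{conj} for any $d\ge4$.

Our main result determines the decoupling constant for all $d$, $p$ and $\bR$. Set
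\[
\fS_p(N,\bR)=\max_{1\le K_0\le K_1\le N}\Big(\frac N{K_0}\Big)^{\frac p2-1}\Big(\frac N{K_1}\Big)^{\frac p2}\prod_{j=1}^d\frac{\min(R_j,K_0^{j-1}K_1)}{\min(R_j,N^j)}
\]
and $\fC_p(N,\bR)=\max\{N^{p/2-1},\fS_p(N,\bR)\}$.

\begin{thm}\label{main}
Let $2\le p<\infty$ and suppose $\gamma$ satisfies \eqref{nondeg}. For every $\epsilon>0$ there is a constant $C=C(\gamma,p,B,\epsilon)$ such that
\begin{equation}\label{dec}
\Big\|\sum_{J\in\cJ(N)}f_J\Big\|_p^p\le CN^\epsilon\,\fC_p(N,\bR)\sum_{J\in\cJ(N)}\|f_J\|_p^p
\end{equation}
whenever \eqref{adm} and \eqref{supp} hold. For all $N$ and $\bR$, this is sharp apart from the factor $CN^\epsilon$.
\end{thm}

The term $N^{p/2-1}$ comes from random signs. The term indexed by $K_0,K_1$ comes from a sum over one arc of length $1/K_0$, with signs that are constant on arcs of length $1/K_1$. For $p\ge d(d+1)/2+1$ it suffices to consider $K_0=K_1=1$, and we obtain the following.

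\begin{cor}\label{expsum}
Let $p\ge d(d+1)/2+1$, $|a_n|\le1$ and $t_n\in[\frac{n-1}N,\frac nN]$. If $Q$ is an axis-parallel box whose side lengths $R_1,\dots,R_d$ satisfy \eqref{adm}, then
\[
\frac1{|Q|}\int_Q\Big|\sum_{n=1}^Na_ne(x\cdot\gamma(t_n))\Big|^pdx\lesssim N^\epsilon\Big(N^{p/2}+\frac{N^p}{\prod_j\min(R_j,N^j)}\Big).
\]
Conjecture \ref{conj} holds for every $d\ge2$. It remains true with coefficients $|a_n|\le 1$, and with $[0,N^{-\beta}]$ replaced by any interval of the same length.
\end{cor}

For example, take $d=4$, $p=12$ and $\bR=(N^4,N^4,N^a,N^{3-a})$ with $3/2\le a\le3$. The corollary gives square root cancellation, and $a=2$ is the case used in \cite{B}.

Heath-Brown observed in an appendix to \cite{DGW} that \eqref{dgw} with $d=3$ improves the fourth derivative test. We can now treat derivatives of every order.

\begin{thm}\label{test}
Let $k\ge4$ and $1\le\omega\le2$. Suppose $\varphi\in C^k([0,N])$ is real valued and $A^{-1}N^{-\omega}\le|\varphi^{(k)}|\le AN^{-\omega}$. Then, for every interval $I\subset[0,N]$,
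\[
\Big|\sum_{n\in I}e(\varphi(n))\Big|\le C_{A,k,\epsilon}N^{1-\frac1p+\epsilon},\quad p=\max\Big\{(k-2)(k-3)+\frac{4k-6}\omega,\ k^2-3k+4\Big\}.
\]
\end{thm}

In this range the $k$-th derivative test of \cite{HB} gives $p=k(k-1)$, so Theorem \ref{test} is stronger for all $1<\omega\le 2$.

\begin{cor}\label{zeta}
For $1/2\le\sigma\le1$ and $t\ge2$, we have $|\zeta(\sigma+it)|\le C_\epsilon t^{0.46(1-\sigma)^{3/2}+\epsilon}$.
\end{cor}

This bound was proved with the constant $0.4918\ldots$ in \cite{HB}, and with $0.4865\ldots$ by Trudgian and Yang \cite{TY}.

We use the high-low method of Guth, Maldague and Wang \cite{GMW}. As in \cite{GM}, we combine multilinear restriction with a decoupling estimate for the high frequency part of a square function. That part is a sum, over a curve of directions, of functions with Fourier support near a cone, as in the analysis of the restricted X-ray transform. The argument of \cite{GM} needs a sharp small cap theorem for the cone, which it obtains from a wave envelope estimate in $\R^3$. (For wave envelope estimates in higher dimensions, see \cite{GMO}.) Our main observation is that no such theorem is needed. Canonical cone decoupling suffices, provided that it is used with weights and at an exponent larger than $p$ (Proposition \ref{cone}). The weighted inequality is a form of refined decoupling \cite{GIOW}. We prove it by iterating projections, as in \cite[Section 3]{KLO}, but onto subspaces whose dimension varies with the scale. We also replace the pruning of wave packets by a truncation of the square function. The functions $f_J$ are then left unchanged, so that we can induct on $N$.

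\smallskip
\noindent{\bf Organization.}
Section \ref{sec:red} reduces the upper bound to a recursive estimate, Proposition \ref{rec}. Section \ref{sec:cone} contains the weighted decoupling inequality, from which Proposition \ref{rec} is deduced in Section \ref{sec:rec}. Theorem \ref{main} and Corollary \ref{expsum} are proved in Section \ref{sec:main}, and the applications in Section \ref{sec:app}.

\smallskip
\noindent{\bf Notation.}
We write $e(t)=e^{2\pi it}$ and $s=p/2$. Implicit constants never depend on $N$, $\bR$ or the functions involved. Exponents written $O(1)$ depend only on $d$ and $p$. We put $f=\sum_Jf_J$, and $f_I=\sum_{J\subset I}f_J$ for a dyadic interval $I$. The projection onto the first $m$ coordinates is $\pi_m$, and $\gamma_\circ(t)=(t,t^2/2!,\dots,t^d/d!)$.

\section{Reduction to a recursive estimate}\label{sec:red}

\subsection{Curves and caps}
We work with a class of curves that is stable under rescaling.

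\begin{defn}
We write $\gamma\in\fV(B)$ if $\|\gamma\|_{C^{d+1}}\le B$ and the determinants in \eqref{nondeg} are at least $1/B$ in absolute value.
\end{defn}

Let $\gamma\in\fV(B)$. If $|t-t'|\le\delta\le1$, Taylor's theorem gives
\begin{equation}\label{nest}
\Theta(t';\lambda,\delta)\subset C\Theta(t;\lambda,\delta),\qquad\gamma(t')-\gamma(t)\in C\Theta(t;\delta,\delta).
\end{equation}
Hence $\supp\widehat{f_I}\subset\gamma(t_I)+C\Theta_I$ for $I\in\cJ(K)$, $K\le N$. Since $|\gamma_1'|\ge1/B$ and $R_1\ge K$, the projections of these sets to the first coordinate have bounded overlap. In particular,
\begin{equation}\label{orth}
\|f_I\|_2^2\lesssim\sum_{J\subset I}\|f_J\|_2^2.
\end{equation}

By \eqref{nondeg} we can factor $(\gamma'(t),\dots,\gamma^{(d)}(t))=L_tU_t$, where $L_t$ is lower triangular and $U_t$ is unipotent upper triangular. Both matrices and their inverses are bounded. Let $D_\delta=\operatorname{diag}(\delta,\dots,\delta^d)$. Then $D_\delta^{-1}U_t^{\pm1}D_\delta=\mathrm{Id}+O(\delta)$, and the ordering in \eqref{adm} gives $L_t^{\pm1}\Pi\subset C\Pi$. So $\Theta(t;\lambda,\delta)$ is comparable to the image under $L_t$ of the box with sides $\max(\lambda\delta^{j-1},R_j^{-1})$, and
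\begin{equation}\label{vol}
|\Theta(t;\lambda,\delta)|^{-1}\sim\prod_{j=1}^d\min(R_j,\lambda^{-1}\delta^{1-j}).
\end{equation}

\subsection{Rescaling}
For $I\in\cJ(K)$ and $\delta=1/K$, let
\[
\gamma_I(u)=D_\delta^{-1}L_{t_I}^{-1}\big(\gamma(t_I+\delta u)-\gamma(t_I)\big),\qquad\bR^K=(R_1K^{-1},\dots,R_dK^{-d}).
\]
We have $\gamma_I(0)=0$, $\gamma_I^{(j)}(0)=e_j+O(\delta)$ for $1\le j\le d$, and $\gamma_I^{(d+1)}=O(\delta)$. Thus
\begin{equation}\label{close}
\|\gamma_I-\gamma_\circ\|_{C^{d+1}}\lesssim\delta.
\end{equation}
Since $L_{t_I}$ is lower triangular, $\gamma_I\in\fV(B')$ for some $B'=B'(B,d)$. The pair $(N/K,\bR^K)$ satisfies \eqref{adm}.

Let $\fD_B(N,\bR)$ be the least constant such that
\[
\|f\|_p^p\le\fD_B(N,\bR)\sum_J\|f_J\|_2^2
\]
whenever $\gamma\in\fV(B)$, \eqref{supp} holds, and $\|f_J\|_\infty\le1$ for all $J$. The map $\xi\mapsto D_\delta^{-1}L_{t_I}^{-1}(\xi-\gamma(t_I))$ takes the caps with $J\subset I$ into caps for $\gamma_I$, $N/K$ and $\bR^K$. Enlarging $B'$, we see that such functions satisfy
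\begin{equation}\label{resc}
\sum_{I\in\cJ(K)}\|f_I\|_p^p\le\fD_{B'}(N/K,\bR^K)\sum_J\|f_J\|_2^2.
\end{equation}

It is convenient to take logarithms. Put $b_j=\log R_j$ and
\begin{align*}
F(x,y)&=\sum_{j=1}^d\min\big(b_j,(j-1)x+y\big),\\
X_k(x,y)&=(s-1)(k-x)+s(k-y)+F(x,y)-F(k,k).
\end{align*}
Then $\log\fS_p(K,\bR)=\max_{0\le x\le y\le k}X_k(x,y)\ge0$, where $k=\log K$.

\begin{lem}\label{mult}
If $1\le K\le N$, then $\fS_p(K,\bR)\,\fC_p(N/K,\bR^K)\le\fC_p(N,\bR)$.
\end{lem}

\begin{proof}
Let $\ell=\log N$. We may assume $k>0$. Fix $0\le x\le y\le k$. By the definitions, $\log\fS_p(N/K,\bR^K)$ is the maximum of $X_\ell(x',y')$ over $k\le x'\le y'\le\ell$. For $u\le v\le u'$, concavity gives
\[
\min(b,u)+\min(b,u')-\min(b,v)\le\min(b,u+u'-v).
\]
Applying this to each term of $F$, we get
\[
X_k(x,y)+X_\ell(x',y')\le X_\ell(x+x'-k,\,y+y'-k)\le\log\fS_p(N,\bR).
\]
Next, let $\theta=k/\ell$. We have
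\[
F(k,k)-F(x,y)=\sum_j\big|[(j-1)x+y,\,jk]\cap(-\infty,b_j]\big|.
\]
The intervals lie in $[0,\infty)$, so the right side does not increase if each $b_j$ is replaced by $\theta b_j$. This means that $X_k(x,y)\le\theta X_\ell(x/\theta,y/\theta)$. Therefore
\[
X_k(x,y)+(s-1)(\ell-k)\le\theta\log\fS_p(N,\bR)+(1-\theta)(s-1)\ell\le\log\fC_p(N,\bR).\qedhere
\]
\end{proof}

\subsection{The recursive estimate}
The next proposition is the main step. Here $c_0=c_0(d)>0$ is a small constant.

\begin{prop}\label{rec}
Let $p\ge4$, $0<\epsilon<\kappa<1/2$, and let $\Lambda\in(N^\epsilon/2,N^\epsilon]$ be dyadic. Suppose that $N$ is large, $\|\gamma-\gamma_\circ\|_{C^{d+1}}\le c_0$, \eqref{supp} holds, and $\|f_J\|_\infty\le1$. Then
\begin{align*}
\|f\|_p^p\lesssim\sum_{I\in\cJ(\Lambda)}\|f_I\|_p^p&+\Lambda^{O(1)}N^{(1+\kappa)(s-1)}\sum_J\|f_J\|_2^2\\
&+\Lambda^{O(1)}\max_{N^\kappa\le K\le N}\fS_p(K,\bR)\sum_{I\in\cJ(K)}\|f_I\|_p^p,
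\end{align*}
where $K$ is dyadic and the implicit constant depends on $d,p,B,\epsilon,\kappa$.
\end{prop}

\begin{cor}\label{restricted}
For $p\ge2$, $B\ge1$ and $\eta>0$, we have $\fD_B(N,\bR)\lesssim N^\eta\fC_p(N,\bR)$.
\end{cor}

\begin{proof}
Let $p\ge4$, and let $\eta_0$ be the infimum of those $\eta>0$ for which the bound holds for every $B$. By \eqref{orth}, $\eta_0\le p-2$. Suppose $\eta_0>0$, and take $\eta>\eta_0$.

Given $B$, we cut $[0,1]$ into boundedly many intervals and rescale. By \eqref{close} and Lemma \ref{mult}, this reduces matters to curves as in Proposition \ref{rec}. That proposition, \eqref{resc} and Lemma \ref{mult} show that the bound holds, for every $B$, with the exponent
\[
\max\big\{(1-\epsilon)\eta,\ C\epsilon+(s-1)\kappa,\ C\epsilon+(1-\kappa)\eta\big\},\qquad C=C(d,p).
\]
Choose $\kappa$ with $(s-1)\kappa<\eta_0/2$, then $\epsilon$ with $C\epsilon<\kappa\eta_0/2$, and then $\eta$ close to $\eta_0$. The new exponent is less than $\eta_0$, a contradiction.

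Now let $2\le p\le4$. By H\"older's inequality and \eqref{orth}, it suffices to check that $\fC_4^{s-1}\le\fC_p$. Let $K=\min(N,\max(R_2,1))$. Keeping only the factors $j=1,2$ in $\fS_4$, we find $\fC_4\le N^2/K$. If $K=N$, we are done. If $K<N$, the choice $K_0=1$, $K_1=K$ gives $\fS_p\ge(N^2/K)^{s-1}$.
\end{proof}

\section{Weighted decoupling for cones}\label{sec:cone}

We start from the decoupling inequality for the cone generated by the moment curve.

\begin{thm}\label{canon}
Let $2\le m\le d$, $q\ge1$ and $B,\Gamma\ge1$. For $u\in\Gamma^{-1}\mathbb Z\cap[0,1)$, suppose $F_u$ is a function on $\R^m$ with Fourier support in
\[
\mathbf S_u=\Big\{\sum_{j=1}^m\mu_j\pi_m\gamma_\circ^{(j)}(u):|\mu_1|\ge B^{-1},\ |\mu_j|\le B\Gamma^{1-j}\text{ for }1\le j\le m\Big\}.
\]
Then, for every $\epsilon>0$,
\[
\Big\|\sum_uF_u\Big\|_{2q}^{2q}\lesssim\Gamma^{(q-m(m-1)/2)_++\epsilon}\Big(\sum_u\|F_u\|_{2q}^2\Big)^q.
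\]
\end{thm}

For $m\ge3$ and $2q\le m(m-1)$ this is proved in \cite{BGHS}. It is the statement of \cite[Theorem 3.3]{KLO} once the order of the coordinates is reversed and $u$ is replaced by $-u$. For $m=2$ and $q=1$ it is Plancherel's theorem. Larger $q$ follow by interpolation with the trivial $L^\infty$ bound. The constant is locally uniform in $q$, and the same is true in the next proposition.

Fix $\lambda\ge R_1^{-1}$. For a dyadic interval $I$, let
\[
\Xi_I=\Theta(t_I;\lambda,|I|),\qquad\|y\|_I=\sup_{\zeta\in\Xi_I}|\zeta\cdot y|.
\]
We also put
\[
\fK_q(\lambda,M)=\max_{1\le M_0\le M}\Big(\frac M{M_0}\Big)^q\prod_{j=1}^d\frac{\min(R_j,\lambda^{-1}M_0^{j-1})}{\min(R_j,\lambda^{-1}M^{j-1})}.
\]

\begin{prop}\label{cone}
Let $\gamma\in\fV(B)$, $q\ge1$, $E\ge1$, and let $M$ be dyadic. For $J\in\cJ(M)$, suppose that
\[
\supp\widehat{h_J}\subset\{\zeta\in B\Xi_J:|\zeta_1|\ge\lambda/B\},\qquad0<Z_J(x+y)\le B(1+\|y\|_J)^EZ_J(x).
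\]
Then, for every $\epsilon>0$, with a constant depending on $d,q,B,E,\epsilon$,
\[
\int\Big|\sum_Jh_J\Big|^{2q}\Big(\sum_JZ_J\Big)^{1-q}\lesssim M^\epsilon\fK_q(\lambda,M)\sum_J\int|h_J|^{2q}Z_J^{1-q}.
\]
\end{prop}

\begin{proof}
For $v\ge1$, let $m(v)\ge1$ be the largest $m\le d$ with $R_m\ge\lambda^{-1}v^{m-1}$, and let $r(v)=\big(q-m(v)(m(v)-1)/2\big)_+$. The function $r$ is nondecreasing. Differentiating in $\log M_0$, we see that
\begin{equation}\label{integral}
\log\fK_q(\lambda,M)=\int_1^Mr(v)\,\frac{dv}v.
\end{equation}

Let $\epsilon_1>0$ be small, and take a dyadic $\Gamma\sim M^{\epsilon_1}$. We may assume that $M$, and hence $\Gamma$, is large. Define
\[
\widetilde Z_J(x)=\sup_yZ_J(x+y)(1+\Gamma^{-d}\|y\|_J)^{-E},
\]
so that $Z_J\le\widetilde Z_J\le B\Gamma^{dE}Z_J$. For a dyadic interval $I$, put
\[
h_I=\sum_{J\subset I}h_J,\qquad\widetilde Z_I=\sum_{J\subset I}\widetilde Z_J,\qquad\Phi(I)=\int|h_I|^{2q}\widetilde Z_I^{1-q}.
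\]
By \eqref{nest}, whenever $I'\subset I$,
\begin{equation}\label{temp}
\widetilde Z_{I'}(x+y)\lesssim(1+\Gamma^{-d}\|y\|_I)^E\widetilde Z_{I'}(x).
\end{equation}
We shall use H\"older's inequality in the form
\begin{equation}\label{holder}
\Big(\sum_ia_i^{1/q}\Big)^q\le\Big(\sum_iz_i\Big)^{q-1}\sum_ia_iz_i^{1-q},\qquad a_i\ge0,\ z_i>0.
\end{equation}
Together with the Cauchy--Schwarz inequality, it shows that
\begin{equation}\label{triv}
\Phi(I)\le n^q\sum_{I'}\Phi(I')
\end{equation}
when $I$ is divided into $n$ dyadic intervals $I'$.

Now let $|I|=\delta\le\Gamma^{-d}$ with $\Gamma/\delta\le M$, and divide $I$ into $\Gamma$ intervals $I'$ of equal length. We claim that
\begin{equation}\label{step}
\Phi(I)\lesssim\Gamma^{r(\Gamma/\delta)+\epsilon_1}\sum_{I'}\Phi(I').
\end{equation}
Let $m=m(\Gamma/\delta)$. If $m=1$, this is \eqref{triv}, so suppose $m\ge2$. Choose a Schwartz function $\psi$ with $\|\psi\|_{2q}=1$ which has Fourier support in $\Gamma^{-d}\Xi_I$ and is adapted to the dual body. Then $h_{I'}\psi(\cdot-x_0)$ has Fourier support in
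\begin{equation}\label{enl}
\{\zeta\in C\Xi_{I'}+\Gamma^{-d}\Xi_I:|\zeta_1|\ge\lambda/(2B)\}.
\end{equation}

Consider the lower triangular matrix $\mathcal A=\lambda^{-1}\delta D_\delta^{-1}L_{t_I}^{-1}$, and write $t_{I'}=t_I+\delta u$. By \eqref{close},
\[
\lambda(\delta/\Gamma)^{j-1}\mathcal A\gamma^{(j)}(t_{I'})=\Gamma^{1-j}\gamma_I^{(j)}(u)=\Gamma^{1-j}\gamma_\circ^{(j)}(u)+O(\Gamma^{-d}).
\]
By the choice of $m$, the set $\pi_m\mathcal A\Pi$ lies in a ball of radius $C\lambda^{-1}\delta^{1-m}R_m^{-1}\le C\Gamma^{1-m}$. Moreover, $\pi_m\mathcal A\Xi_I$ is bounded and $|(\mathcal A\zeta)_1|\sim|\zeta_1|/\lambda$. Hence $\pi_m\mathcal A$ maps the set \eqref{enl} into $\mathbf S_u$, with a larger $B$.

We change variables, apply Theorem \ref{canon} with the last $d-m$ variables frozen, and use Minkowski's inequality. Writing $a_{I'}(x_0)=\|h_{I'}\psi(\cdot-x_0)\|_{2q}^{2q}$, we obtain
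\[
a_I(x_0)\lesssim\Gamma^{r(\Gamma/\delta)+\epsilon_1}\Big(\sum_{I'}a_{I'}(x_0)^{1/q}\Big)^q.
\]
Apply \eqref{holder} with $z_{I'}=\widetilde Z_{I'}(x_0)$, multiply by $\widetilde Z_I(x_0)^{1-q}$, and integrate in $x_0$. By \eqref{temp}, $\int a_{I'}\widetilde Z_{I'}^{1-q}\sim\Phi(I')$, and likewise for $I$. This proves \eqref{step}.

Finally, we pass from $[0,1]$ to intervals of length $\Gamma^{-d}$ by \eqref{triv}, apply \eqref{step} as long as possible, and reach $\cJ(M)$ by one more use of \eqref{triv}. There are $O(1/\epsilon_1)$ steps. Since $r$ is nondecreasing and at most $q$, \eqref{integral} bounds the product of the factors $\Gamma^{r(\Gamma/\delta)}$ by $\Gamma^q\fK_q(\lambda,M)$. All the other losses, including the comparison of $Z_J$ with $\widetilde Z_J$, total at most $CM^{C(d,q,E)\epsilon_1}$. It remains to take $\epsilon_1$ small.
\end{proof}

\section{Proof of Proposition \ref{rec}}\label{sec:rec}

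Let $\cK$ consist of $N$ and the powers $\Lambda,\Lambda^2,\dots$ that are less than $N$. For $K\in\cK\setminus\{N\}$, let $K^+$ be the next element of $\cK$. The \emph{children} of $I\in\cJ(K)$ are the intervals $I'\in\cJ(K^+)$ contained in $I$. Note that $\#\cK\lesssim1$. Let $K_*$ be the least element of $\cK$ with $K_*\ge N^\kappa$.

\subsection{Reduction}
We use the broad-narrow argument of \cite{BG}. At a given point $x$, the intervals $I\in\cJ(\Lambda)$ with $|f_I(x)|\ge|f(x)|/(2\Lambda)$ account for at least half of $|f(x)|$. Either there are fewer than $2d$ of them, or $d$ of them are pairwise nonadjacent. Hence
\[
|f|^p\le(4d)^p\sum_{I\in\cJ(\Lambda)}|f_I|^p+(2\Lambda)^p\sum_{I_1,\dots,I_d}\min_i|f_{I_i}|^p,
\]
where the last sum is over pairwise nonadjacent intervals in $\cJ(\Lambda)$.

Fix such a tuple. Let $\alpha_0=C_2(K_*N)^{1/2}$, with a large constant $C_2$. By \eqref{orth}, the set where $\min_i|f_{I_i}|\le\alpha_0$ contributes at most $C\alpha_0^{p-2}\sum_J\|f_J\|_2^2$, which is acceptable. We also have $|f_{I_i}|\le N$ and $\log N\lesssim\Lambda$. So it suffices to show that, for $\alpha_0\le\alpha\le N$, the set $U=\{\min_i|f_{I_i}|\ge\alpha\}$ satisfies
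\begin{equation}\label{goal}
\alpha^p|U|\lesssim\Lambda^{O(1)}\max_{N^\kappa\le K\le N}\fS_p(K,\bR)\sum_{I\in\cJ(K)}\|f_I\|_p^p.
\end{equation}

\subsection{Truncated square functions}
Put $E_N=d+1$ and $E_K=E_{K^+}+d+1$. For $K\in\cK$ and $I\in\cJ(K)$, let
\[
|y|_I=\sup_{\zeta\in\Theta_I}|\zeta\cdot y|,\qquad W_I(x)=\sup_y|f_I(x+y)|^2(1+|y|_I)^{-E_K}.
\]
Let $A=C_1\Lambda N/\alpha$, where $C_1\ge 1$ is a large constant, and define
\[
V_I=\min(W_I,A^2),\qquad g_K=\sum_{I\in\cJ(K)}V_I,\qquad Z_I=\sum_{I'\text{ child of }I}V_{I'}.
\]
Clearly $|f_I|^2\le W_I$ and $g_N\le N$. Also,
\begin{equation}\label{slow}
W_I(x+y)\le(1+|y|_I)^{E_K}W_I(x),
\end{equation}
and the same inequality holds for $V_I$.

Fix a Schwartz function $\phi$ on $\R$ such that $\widehat\phi=1$ on $[-1,1]$ and $\supp\widehat\phi\subset[-2,2]$. We write $\phi_r=r^{-1}\phi(\cdot/r)$, and $*_1$ for convolution in the first variable.

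\begin{lem}\label{low}
Let $I\in\cJ(K)$. Then $\int W_I^s\lesssim\|f_I\|_p^p$. If $K<N$, we also have
\[
V_I\lesssim\Lambda Z_I,\qquad V_I*_1|\phi_{K^+}|\lesssim Z_I.
\]
The constants do not depend on $A$.
\end{lem}

\begin{proof}
Let $w_I(y)=|\Theta_I|(1+|y|_I)^{-E_K}$. The Fourier support of $f_I$ lies in a translate of $C\Theta_I$, so $|f_I|^2\lesssim|f_I|^2*w_I$. Since $w_I(z+y)\le(1+|y|_I)^{E_K}w_I(z)$, it follows that
\begin{equation}\label{peetre}
W_I\lesssim|f_I|^2*w_I.
\end{equation}
Young's inequality gives the first assertion.

For a child $I'$ we have $|y|_{I'}\lesssim|y|_I$. Hence $W_I\lesssim\Lambda\sum_{I'}W_{I'}$ by the Cauchy--Schwarz inequality. The second assertion follows, because $\min(\cdot,A^2)$ is subadditive.

For the third, take a Schwartz function $\chi$ on $\R$ with $|\chi|\ge1$ on $[0,1]$ and $\supp\widehat\chi\subset[-1,1]$. For fixed $x$ and $l\in\mathbb Z$, the functions $u\mapsto\chi(u/K^+-l)f_{I'}(x-ue_1)$ have boundedly overlapping Fourier supports. As $|e_1|_{I'}\lesssim1/K^+$, Plancherel's theorem gives
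\[
\frac1{K^+}\int_{lK^+}^{(l+1)K^+}|f_I(x-ue_1)|^2du\lesssim(1+|l|)^{E_{K^+}}\sum_{I'}W_{I'}(x).
\]
Summing in $l$ yields $|f_I|^2*_1|\phi_{K^+}|\lesssim\sum_{I'}W_{I'}$. By \eqref{slow} and the choice of $E_K$, we have $W_{I'}*w_I\lesssim W_{I'}$. So \eqref{peetre} gives $W_I*_1|\phi_{K^+}|\lesssim\sum_{I'}W_{I'}$, and therefore
\[
V_I*_1|\phi_{K^+}|\lesssim\min\Big(\sum_{I'}W_{I'},A^2\Big)\le Z_I.\qedhere
\]
\end{proof}

Let $G_N=N$ and $G_K=C_0G_{K^+}$, where $C_0$ is a large constant, and put $G=\max_KG_K\sim N$. The constants are chosen in the order $C_0,C_1,C_2$. For $K\in\cK$ with $K_*\le K<N$, define
\[
\Omega_K=\{x:g_K(x)>G_K,\ \ g_{K'}(x)\le G_{K'}\text{ for all }K'\in\cK,\ K'>K\}.
\]
The next lemma shows that the terms affected by the truncation can be discarded.

\begin{lem}\label{discard}
Let $K\in\cK$, and suppose that $g_{K'}(x_0)\le G$ for all $K'\ge K$ in $\cK$. Let $f_i^\flat$ be the sum of the $f_I$ with $I\in\cJ(K)$, $I\subset I_i$ and $W_I(x_0)\le A^2$. If $|x-x_0|_I\lesssim1$ for all dyadic $I$ with $1/N\le|I|\le1/K$, then
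\[
|f_{I_i}(x)-f_i^\flat(x)|\le\alpha/2.
\]
\end{lem}

\begin{proof}
Call $I$ \emph{large} if $W_I(x_0)>A^2$. At each scale $K'\ge K$ there are at most $G/A^2$ large intervals. There are none at scale $N$, since $A\ge1$. Now $f_{I_i}-f_i^\flat$ is a sum over large intervals. We replace each large interval by its children, and repeat until no large interval is left. Every remaining term comes from a child of a large interval, and is $O(A)$ at $x$ by \eqref{slow}. The total is therefore at most $C\Lambda G/A$. This is at most $\alpha/2$ if $C_1$ is large.
\end{proof}

Suppose that $x\in U$ lies in none of the sets $\Omega_K$. Then Lemma \ref{discard} applies with $K=K_*$ and $x_0=x$. By the Cauchy--Schwarz inequality, $\alpha/2\le|f_1^\flat(x)|\le(K_*G)^{1/2}$. This is impossible if $C_2$ is large. Thus the sets $\Omega_K$ cover $U$, and from now on we fix $K$.

Tile $\R^d$ by axis-parallel boxes $P$ with sides $\ell_j=\min(K,R_j)$. Let $\Omega_K^*$ be the union of the boxes that meet $\Omega_K$. If $|I|\le1/K$, then $\Theta_I\subset C\prod_j[-\ell_j^{-1},\ell_j^{-1}]$. Consequently,
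\begin{equation}\label{box}
|x-x'|_I\lesssim1\quad\text{for }x,x'\in P.
\end{equation}
We first estimate $|\Omega_K^*|$, and then the density of $U$ in each of its boxes.

\subsection{The high frequency part}

\begin{lem}\label{high}
If $s-1\le q\le2s$, then
\[
|\Omega_K^*|\lesssim\Lambda^{O(1)}N^{-q-1}\Big(\frac N\alpha\Big)^{2(q+1-s)}\fK_q(K^{-1},K)\sum_{I'\in\cJ(K^+)}\|f_{I'}\|_p^p.
\]
\end{lem}

\begin{proof}
For $I\in\cJ(K)$, take a Schwartz function $\psi_I\ge0$ of integral one which has Fourier support in $\Theta_I$ and is adapted to the dual body. By \eqref{slow}, $\widetilde V_I:=V_I*\psi_I\sim V_I$. We decompose
\[
\widetilde V_I=\widetilde V_I*_1\phi_{K^+}+\sum_\lambda h_{I,\lambda},\qquad h_{I,\lambda}=\widetilde V_I*_1(\phi_{1/(2\lambda)}-\phi_{1/\lambda}),
\]
where $\lambda$ is dyadic and $1/K^+\le\lambda\lesssim1/K$. Lemma \ref{low} gives
\[
g_K\lesssim g_{K^+}+\sum_\lambda\Big|\sum_Ih_{I,\lambda}\Big|.
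\]
By \eqref{slow} and \eqref{box}, on $\Omega_K^*$ we have $g_K\gtrsim C_0G_{K^+}$ and $g_{K^+}\lesssim G_{K^+}$, with constants independent of $C_0$. Choosing $C_0$ large, we obtain
\begin{equation}\label{dom}
\sum_\lambda\Big|\sum_Ih_{I,\lambda}\Big|\ge N\quad\text{and}\quad\sum_I(Z_I+1)\lesssim N\qquad\text{on }\Omega_K^*.
\end{equation}
Moreover, $\widetilde V_I\lesssim\Lambda Z_I$, and $|e_1|_{I'}\lesssim1/K^+\le\lambda$ for each child $I'$. So \eqref{slow} gives
\begin{equation}\label{hz}
|h_{I,\lambda}|\lesssim\Lambda Z_I.
\end{equation}

Fix $\lambda$, put $M=K/\Lambda$, and for $\hat I\in\cJ(M)$ let
\[
h_{\hat I}=\sum_{I\subset\hat I}h_{I,\lambda},\qquad Z_{\hat I}=\sum_{I\subset\hat I}(Z_I+1).
\]
We check the hypotheses of Proposition \ref{cone}. A point $\zeta\in\supp\widehat{h_{I,\lambda}}$ satisfies $\lambda\le|\zeta_1|\le4\lambda$, and it lies in $\sum_j\lambda_j\gamma^{(j)}(t_I)+\Pi$ for some $|\lambda_j|\le K^{-j}$. Its first coordinate shows that $|\lambda_1|\lesssim\lambda+K^{-2}+R_1^{-1}\lesssim\lambda$. For $j\ge2$ we have $K^{-j}\le\lambda M^{1-j}$. Thus $\zeta\in C\Xi_{\hat I}$ by \eqref{nest}. In the same way $\Theta_{I'}\subset C\Xi_{\hat I}$ for each $I'\in\cJ(K^+)$ contained in $\hat I$. Hence \eqref{slow} gives the required condition on $Z_{\hat I}$, with $E=E_{K^+}$.

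Note that $q\ge1$, that there are $O(\Lambda)$ values of $\lambda$, and that $\fK_q(\lambda,M)\lesssim\Lambda^{O(1)}\fK_q(K^{-1},K)$. By \eqref{dom}, Proposition \ref{cone} and \eqref{hz},
\begin{align*}
N^{q+1}|\Omega_K^*|&\lesssim\Lambda^{O(1)}\max_\lambda\int\Big|\sum_{\hat I}h_{\hat I}\Big|^{2q}\Big(\sum_{\hat I}Z_{\hat I}\Big)^{1-q}\\
&\lesssim\Lambda^{O(1)}\fK_q(K^{-1},K)\sum_{I'\in\cJ(K^+)}\int V_{I'}^{q+1}.
\end{align*}
Since $V_{I'}^{q+1}\le A^{2(q+1-s)}W_{I'}^s$, the first assertion of Lemma \ref{low} completes the proof.
\end{proof}

\subsection{Multilinear estimate}
For real $m\in[1,d]$, define
\[
T_m=\exp\int_0^m\big(\log K-b_{\lceil v\rceil}\big)_+\,dv.
\]
For an integer $m$ this equals $\prod_{j\le m}(K/\ell_j)$.

\begin{lem}\label{multi}
For $1\le m\le d$, we have $|U\cap\Omega_K^*|\lesssim\Lambda^{O(1)}T_m(N/\alpha^2)^m|\Omega_K^*|$.
\end{lem}

\begin{proof}
By taking geometric means, we may assume that $m$ is an integer. Consider the map
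\[
(t_1,\dots,t_m)\mapsto\pi_m\sum_{i\le m}\gamma(t_i)\qquad\text{on }I_1\times\dots\times I_m.
\]
Its Jacobian is the Vandermonde determinant of $t_1,\dots,t_m$ times the determinant of the divided differences of $\pi_m\gamma'$. For $\gamma_\circ$ the latter matrix is triangular, with constant nonzero diagonal. So, for small $c_0$, the Jacobian is $\gtrsim\Lambda^{-O(1)}$ in absolute value. The domain can therefore be divided into $\lesssim\Lambda^{O(1)}$ cubes, on each of which the map has an inverse with Lipschitz constant $\lesssim\Lambda^{O(1)}$. It follows that $\lesssim\Lambda^{O(1)}T_m$ points of $(K^+)^{-1}\mathb{Z}^m$ in the domain are mapped into any given box with sides $O(\ell_j^{-1})$, $1\le j\le m$.

Let $P$ be one of the boxes in $\Omega_K^*$, and choose $x_0\in P\cap\Omega_K$. We apply Lemma \ref{discard} at the scale $K^+$. By \eqref{box}, $|f_i^\flat|\ge\alpha/2$ on $U\cap P$. Take a Schwartz function $\psi_P$ adapted to $P$, with $|\psi_P|\ge1$ on $P$ and Fourier support in $\prod_j[-\ell_j^{-1},\ell_j^{-1}]$. Expand the product $\psi_P\prod_{i\le m}f_i^\flat$. By the count above, the Fourier supports of the terms have overlap $\lesssim\Lambda^{O(1)}T_m$. Plancherel's theorem and \eqref{slow} now give
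\[
\alpha^{2m}|U\cap P|\lesssim\Lambda^{O(1)}T_m|P|\prod_{i\le m}\ \sum_{\substack{I\in\cJ(K^+),\ I\subset I_i\\ W_I(x_0)\le A^2}}W_I(x_0).
\]
Each sum on the right is at most $g_{K^+}(x_0)\lesssim N$. Summing over $P$ proves the lemma.
\end{proof}

\subsection{Completing the proof}
Let $1\le m\le\min(s,d)$, and take $q=2s-m-1$. With this choice the powers of $\alpha$ and $N$ in Lemmas \ref{high} and \ref{multi} cancel, and we get
\begin{equation}\label{comb}
\alpha^p|U\cap\Omega_K|\lesssim\Lambda^{O(1)}\,T_m\,\fK_{2s-m-1}(K^{-1},K)\sum_{I\in\cJ(K^+)}\|f_I\|_p^p.
\end{equation}
Since $\fS_p(K,\bR)\le\Lambda^{O(1)}\fS_p(K^+,\bR)$, the estimate \eqref{goal} is a consequence of \eqref{comb} and the following lemma.

\begin{lem}
There is an $m\in[1,\min(s,d)]$ with $T_m\,\fK_{2s-m-1}(K^{-1},K)\le\fS_p(K,\bR)$.
\end{lem}

\begin{proof}
Let $k=\log K$. The logarithm of the left side is the maximum over $x\in[0,k]$ of
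\[
Y(m,x)=\log T_m+(2s-m-1)(k-x)+F(x,k)-F(k,k).
\]
This function is convex in $m$ and concave in $x$. By the minimax theorem, it suffices to find, for each $x$, an $m$ and a $y\in[x,k]$ such that $Y(m,x)\le X_k(x,y)$. This inequality reads
\begin{equation}\label{lp}
\log T_m+(s-m)(k-x)\le s(k-y)-\big(F(x,k)-F(x,y)\big).
\end{equation}
Let $\nu(u)=\#\{j:b_j\ge u\}$. This function is nonincreasing, and $\nu\ge1$ on $[0,k]$. Since $F(x,k)-F(x,y)\le\int_y^k\nu$, a suitable choice of $y$ makes the right side of \eqref{lp} at least $\int_x^k(s-\nu)_+$.

Take $m=\min(s,\nu(x))$. Then $b_j\ge x$ for $j\le\lceil m\rceil$, so $\log T_m=\int_x^k(m-\nu)_+$. On $[x,k]$ we have $(m-\nu)_++(s-m)=(s-\nu)_+$. Hence the left side of \eqref{lp} equals $\int_x^k(s-\nu)_+$.
\end{proof}

This completes the proof of Proposition \ref{rec}.

\section{Proof of Theorem \ref{main}}\label{sec:main}

\subsection{Proof of the estimate \eqref{dec}}
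The case $p=2$ is \eqref{orth}. Let $p>2$. Choose smooth multipliers $\eta_J$ which equal $1$ on $\gamma(t_J)+B\Theta_J$, are supported in $\gamma(t_J)+2B\Theta_J$, and have kernels uniformly bounded in $L^1$. For functions $u=(u_J)$ on $\cJ(N)\times\R^d$, define $Tu=\sum_J\eta_J(D)u_J$. If $|u|\le\mathbf 1_E$, Corollary \ref{restricted} gives
\[
\|Tu\|_r^r\lesssim N^\epsilon\fC_r(N,\bR)|E|,\qquad r\ge2.
\]
We use this with $r=p\pm\epsilon$, noting that $\fC_{p\pm\epsilon}\le N^\epsilon\fC_p$. Interpolation of restricted type estimates yields $\|Tu\|_p^p\lesssim N^{C\epsilon}\fC_p\sum_J\|u_J\|_p^p$. Taking $u_J=f_J$ proves \eqref{dec}. \qed

\subsection{Sharpness}
First let $f_J=\pm e(x\cdot\gamma(t_J))\psi(x)$, where $\supp\widehat\psi\subset\Pi$ and the signs are random. Khintchine's inequality shows that the best constant in \eqref{dec} is $\gtrsim N^{s-1}$.

Next, fix dyadic numbers $K_0\le K_1\le N$ and an interval $I\in\cJ(K_0)$. For $J\not\subset I$ let $f_J=0$. For $J\subset I$, let $\widehat{f_J}\ge0$ be a bump function of integral one adapted to $\gamma(t_J)+\Theta_J$. Then
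\[
\sum_J\|f_J\|_p^p\sim\frac N{K_0}\prod_j\min(R_j,N^j).
\]
Put $\Theta=\Theta(t_I;K_1^{-1},K_0^{-1})$. If $I'\in\cJ(K_1)$ and $I'\subset I$, then $\widehat{f_{I'}}$ is nonnegative and has mass $N/K_1$. By \eqref{nest}, it is supported in a translate of $C\Theta$. Hence $|f_{I'}|\gtrsim N/K_1$ on a small dilate of the dual body of $\Theta$, and this set does not depend on $I'$. By Khintchine's inequality and \eqref{vol}, there is a choice of signs for which
\[
\Big\|\sum_{I'}\pm f_{I'}\Big\|_p^p\gtrsim\Big(\frac{K_1}{K_0}\Big)^s\Big(\frac N{K_1}\Big)^{2s}\prod_j\min(R_j,K_0^{j-1}K_1).
\]
The quotient of the last two displays is the term indexed by $K_0,K_1$ in $\fS_p(N,\bR)$. So the best constant is $\gtrsim\fC_p(N,\bR)$. \qed

\subsection{Proof of Corollary \ref{expsum}}
The assumption on $p$ implies $s\ge d$. Since $K_0\le K_1$, we get
\[
K_0^{1-s}K_1^{-s}\prod_j\min(R_j,K_0^{j-1}K_1)\le K_0^{\frac{d(d-1)}2+1-s}K_1^{d-s}\le K_0^{\frac{d(d+1)}2+1-p}\le1.
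\]
Thus $\fS_p(N,\bR)\le N^{p-1}\prod_j\min(R_j,N^j)^{-1}$. Take $\psi_Q$ with $|\psi_Q|\ge1$ on $Q$, $\supp\widehat{\psi_Q}\subset\Pi$ and $\|\psi_Q\|_p^p\sim|Q|$. The first assertion follows by applying Theorem \ref{main} to the functions $a_ne(x\cdot\gamma(t_n))\psi_Q(x)$.

For \eqref{dgw}, we may assume that $N$ is dyadic by adding zero coefficients. Take $\gamma(t)=(t,\dots,t^d)$ and $t_n=n/N$, and replace $x_j$ by $N^{-j}x_j$. By periodicity, we may average over a box with $R_1=\dots=R_{d-1}=N^d$ and $R_d=N^{d-\beta}\ge N$. This gives \eqref{dgw} for $p\ge d(d+1)-2\beta$, because
\[
d(d+1)-2\beta\ge d^2-d+2\ge d(d+1)/2+1.
\]
At $p=d(d+1)-2\beta$ the two terms in \eqref{dgw} agree, so smaller $p$ follow by H\"older's inequality. \qed

\section{Applications to exponential sums}\label{sec:app}

\subsection{Proof of Theorem \ref{test}}
We follow the method of \cite{HB}, using \eqref{dgw} in place of Vinogradov's mean value theorem and a shorter shift. Put $d=k-1$, $\lambda=N^{-\omega}$, and
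\[
H=\max\big(\lambda^{-1/(2k-3)},\ (N\lambda)^{-1/(k-2)}\big).
\]
Then $H\le N^{1/2}$ and $H^k\lambda\le1$. Define $\beta$ by $H^{-\beta}=N\lambda$. We have
\[
\beta=\min\big((2k-3)(1-\omega^{-1}),\,k-2\big)\in[0,d-1],\qquad p=d(d+1)-2\beta.
\]

On $\mathbb T^{d-1}\times\R$, let
\[
S^*(x)=\max_{H'\le H}\Big|\sum_{1\le h\le H'}e(x_1h+\dots+x_dh^d)\Big|.
\]
Let $Q_n$ be the box given by $|x_j-\varphi^{(j)}(n)/j!|\le H^{-j}$ for $1\le j\le d$. These boxes have a common volume $v\sim H^{-d(d+1)/2}$. Since $H^k\lambda\le1$, Taylor's theorem and partial summation give
\[
\Big|\sum_{1\le h\le H}e(\varphi(n+h))\Big|\lesssim S^*(x),\qquad x\in Q_n,\quad0\le n\le N-H.
\]
Hence, with $\nu=\sum_n\mathbf 1_{Q_n}$,
\begin{equation}\label{shift}
\Big|\sum_{n\in I}e(\varphi(n))\Big|\lesssim H+\frac1{Hv}\int\nu S^*.
\end{equation}
On the support of $\nu$, the coordinate $x_d$ lies in an interval of length $O(H^{-\beta})$. Completing the sum in $S^*$ translates $x_1$ and costs a factor $\log H$. So Corollary \ref{expsum} gives
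\[
\int_{\supp\nu}(S^*)^p\lesssim H^{p+\epsilon}v.
\]
Let $\mathcal N$ be the number of pairs $(n,n')$ with $Q_n\cap Q_{n'}\ne\emptyset$. Then $\int\nu\lesssim Nv$ and $\int\nu^2\le\mathcal Nv$. By H\"older's inequality, \eqref{shift} is $\lesssim H+N^{1-2/p+\epsilon}\mathcal N^{1/p}$. It remains to show that $\mathcal N\lesssim N\log N$.

Suppose that $Q_n$ meets $Q_{n+a}$, where $a\ge1$. The last coordinate forces $a\lesssim H^{1-k}/\lambda$. The previous one forces
\[
\frac{\varphi^{(k-2)}(n+a)-\varphi^{(k-2)}(n)}{(k-2)!}
\]
to be within $2H^{2-k}$ of an integer. As a function of $n$, this expression is monotone with derivative of size $\sim a\lambda$. So, for fixed $a$, the number of such $n$ is
\[
\lesssim(Na\lambda+1)\Big(\frac{H^{2-k}}{a\lambda}+1\Big).
\]
Summing over $a\le N$ with $a\lesssim H^{1-k}/\lambda$, we find
\[
\mathcal N\lesssim N+NH^{3-2k}\lambda^{-1}+H^{2-k}\lambda^{-1}\log N\lesssim N\log N,
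\]
by the choice of $H$. \qed

\subsection{Proof of Corollary \ref{zeta}}
Let $N=t^{1/\tau}$ with $\tau\ge2$. We claim that
\begin{equation}\label{zsum}
\max_{N'\le2N}\Big|\sum_{N<n\le N'}n^{it}\Big|\lesssim t^\epsilon N^{1-c/\tau^2},\qquad c=0.705.
\end{equation}
Given this, the approximate functional equation and partial summation bound $|\zeta(\sigma+it)|$ by $Ct^{\mu+\epsilon}$, where
\[
\mu=\max_{\tau>0}\Big(\frac{1-\sigma}\tau-\frac c{\tau^3}\Big)=\frac2{3\sqrt{3c}}(1-\sigma)^{3/2}\le0.46(1-\sigma)^{3/2}.
\]

The claim is trivial for $\tau>1/\epsilon$. Otherwise, we apply Theorem \ref{test} to the phase $\frac t{2\pi}\log n$, with $k=\lfloor\tau\rfloor+2$ and $\omega=k-\tau$. Writing $l=\lfloor\tau\rfloor$ and $u=\tau-l$, we have
\[
p=l(l+1)+2\max\Big(1,\frac{1+lu}{2-u}\Big)\le\tau^2+\tau+2.
\]
For $\tau\ge4$ this proves \eqref{zsum}, since $\tau^2/(\tau^2+\tau+2)\ge8/11$. For $2\le\tau\le4$, the sum is $O(N^{1-\rho+\epsilon})$ with $\rho$ as follows.
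\[
\renewcommand{\arraystretch}{1.6}
\begin{array}{c|ccccc}
\tau&[2,2.45]&[2.45,3]&[3,\frac{22}7]&[\frac{22}7,\frac{13}4]&[\frac{13}4,4]\\ \hline
\rho&\frac12-\frac{13\tau}{84}&\frac{4-\tau}{18-2\tau}&\frac{4-\tau}{12}&\frac1{14}&\frac{5-\tau}{44-6\tau}
\end{array}
\]
The first entry is given by Bourgain's exponent pair $(\frac{13}{84}+\epsilon,\frac{55}{84}+\epsilon)$ \cite{B}. The third follows by cutting the sum into pieces of length $N^{4-\tau}$ and using Theorem \ref{test} with $k=4$ and $\omega=1$. The other entries are the values of $1/p$.

In the fourth range, $\tau^2\rho\ge242/343>c$. In each of the others, clearing denominators turns $\tau^2\rho\ge c$ into the nonnegativity of a cubic that is concave on that range. One checks this at the two endpoints. This proves \eqref{zsum}. \qed

\end{document}
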